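\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}
\newcommand{\ket}[1]{\left|#1\right\rangle}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Cov}{\mathbf{Cov}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ep}{\epsilon}
\newcommand{\tO}{\tilde{O}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}
\title{Optimal Quantum Speed-up for Approximating\\ Ising Partition Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a quantum algorithm that approximates the partition function of the ferromagnetic Ising model to relative error $\ep$ in time $\tO(\sqrt{mn/\ep}+n/\ep)$. It works on every graph with $n$ vertices and $m$ edges, for all coupling strengths and at every temperature, with no assumption on spectral gaps. For $\ep=\Omega(n/m)$ we prove a lower bound that matches up to logarithmic factors. Every classical algorithm needs $\Omega(m)$ queries, so the speed-up on dense graphs is unconditional. We also sample the Gibbs distribution to any constant accuracy in time $\tO(\sqrt{mn})$.

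The algorithm anneals a quantum sample of the high-temperature expansion and collects the free energy in its phase. The cost is set by the autocorrelation of a single observable, which we bound with canonical paths of total length at most the number of vertices. A contraction of strongly coupled spins lets us run the quantum walk without reading most of the graph.
\end{abstract}

\section{Introduction}

Quantum walks \cite{Szegedy} accelerate many algorithms that are built from Markov chains. Wocjan, Chiang, Abeyesinghe and Nagaj \cite{WCAN} showed this for fully polynomial randomized approximation schemes (FPRAS) for partition functions, with the Jerrum--Sinclair scheme for the Ising model \cite{JS} as a motivating example. For a cooling schedule of length $\ell$ and chains with spectral gap $\delta$, their algorithm takes $\tO(\ell^2/(\ep\sqrt\delta))$ walk steps. Later work allowed adaptive schedules, whose length is about the square root of the number of spins \cite{Montanaro,HW,AHNTW}. Cornelissen and Hamoudi \cite{CH} reduced the factor $\ell^2$ to $\ell^{3/2}$, and a recent estimator of Zhang \cite{Zhang} uses only $\tO(\ell/\ep)$ reflections about quantum samples.

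These bounds count calls to a black box. The running time for a given model still depends on the gap and on the cost of one step. In this paper, we determine the total quantum running time for the ferromagnetic Ising model over a wide range of accuracies.

Let $G=(V,E(G))$ be a simple graph with $n\ge2$ vertices and at most $m$ edges, where $n\le m\le n^2$. Each edge has a coupling $J_e\in[0,\infty]$, which includes the inverse temperature. The task is to estimate
\begin{equation}\label{eq:Z}
Z=\sum_{\sigma\in\{\pm1\}^V}\exp\Big(-2\sum_{uv\in E(G):\ \sigma_u\ne\sigma_v}J_{uv}\Big).
\end{equation}
External fields of a common sign are covered by adding one vertex. An oracle returns the degree of a vertex, its $i$-th neighbor in sorted order, and the corresponding coupling. Since couplings may vanish, matrix access is the special case of the complete graph. \emph{Time} counts oracle calls, elementary gates and quantum random-access gates, which swap an addressed memory qubit with a fixed one. The notation $\tO$ hides powers of $\log(n/\ep)$.

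Jerrum and Sinclair \cite{JS} gave an FPRAS for \eqref{eq:Z} at all temperatures. The worm process \cite{CGHT} and the random-cluster dynamics \cite{GJ} also mix in polynomial time. Feng, Guo and Zhang \cite{FGZ} recently obtained an $\tO(n^2)$-time sampler at zero field and fixed temperature, and the generic reduction from counting to sampling uses $\tO(n/\ep^2)$ samples \cite{SVV}. The quantum bounds stated for the Ising model in \cite{Montanaro,CH}, the better being $\tO(n^{5/4}/\ep)$, require bounded degree and high temperature. At general temperatures, suppose we were granted chains with $1/\delta=\tO(n^2)$ along a schedule of length $\tO(\sqrt n)$. The best black-box bound would then be $\tO(n^{3/2}/\ep)$ walk steps, before paying for their implementation.

We prove the following.

\begin{theorem}\label{th:main}
For every ferromagnetic Ising model and every $\ep\in(0,1)$, a quantum algorithm outputs $\hat Z$ with $\Pr[(1-\ep)Z\le\hat Z\le(1+\ep)Z]\ge\frac34$ in time
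\begin{equation}\label{eq:main}
\tO\left(\sqrt{\frac{mn}{\ep}}+\frac n\ep\right).
\end{equation}
A sample within total variation distance $\ep$ of the Gibbs distribution can be produced in time $\tO(\sqrt{mn}/\ep^2)$. The hidden factors do not depend on the couplings.
\end{theorem}

\begin{theorem}\label{th:lower}
Let $4n\le m\le\binom n2$ and $\ep\le\frac1{100}$. Estimating $Z$ as above requires $\Omega(\min\{m,\sqrt{mn/\ep}\})$ quantum queries, and $\Omega(m)$ classical randomized queries.
\end{theorem}

Thus \eqref{eq:main} is optimal up to logarithmic factors whenever $\ep=\Omega(n/m)$. On lattices and other sparse graphs it is $\tO(n/\ep)$, including at the critical temperature. In \eqref{eq:Z} the ground state energy is zero. The normalization $\sum_\sigma\exp(\sum J_{uv}\sigma_u\sigma_v)$ differs by the factor $\exp(\sum_eJ_e)$, and computing this factor directly gives total time $\tO(m+n/\ep)$.

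The improvement has three sources. First, we replace the spectral gap by a covariance inequality for the one observable that drives the annealing. Second, we prove this inequality for a worm-type chain on every graph of bounded weighted degree. Third, we reduce any graph to that case in sublinear time. Only the remaining couplings larger than $\ep$ are listed, and the walk queries the others as it runs. Balancing these two costs gives the factor $1/\sqrt\ep$.

We build on several earlier ideas. The subgraph expansion, the annealing in the external field and the encoding of canonical paths are those of \cite{JS}, and our chain is a variant of the worm algorithm \cite{PS}. Covariance inequalities for a single observable go back to Kipnis and Varadhan \cite{KV}. Restricted Poincar\'e inequalities have recently been used for classical counting and sampling in \cite{CVY,FGZ}, and \cite{FGZ} also reduces dense Ising models to sparse ones, by cut sparsification. Our annealing circuit is a transducer in the sense of Belovs, Jeffery and Yolcu \cite{BJY}. Its time-ordered form and its compilation into gates follow work on Hamiltonian simulation \cite{CGWZ,CGJLWZ}. Electric flows serve as catalysts for quantum walk transducers in \cite{ARZ,CAG}, and logarithms of ratios are accumulated in a phase in \cite{Zhang}. Storing the largest weights to speed up state preparation appears in \cite{Hamoudi}.

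Section~\ref{sec:classical} introduces the chain and proves the covariance inequality. Section~\ref{sec:box} gives the quantum algorithm with the walk as a black box, and Section~\ref{sec:fpras} removes the black box and proves Theorem~\ref{th:main}. Section~\ref{sec:lower} proves Theorem~\ref{th:lower}, and Section~\ref{sec:conclusions} lists open questions. The circuit for one walk step is in Appendix~\ref{sec:walk}.

\section{Structure of the Classical Chain}\label{sec:classical}

In this section we work with an Ising model on a simple graph $H$ with $N\ge2$ vertices, called \emph{sites}. We put $t_e=\tanh J_e\in(0,1]$ and assume that
\begin{equation}\label{eq:degree}
\sum_{e\ni x}t_e\le3\qquad\text{for every site }x.
\end{equation}
Section~\ref{sec:fpras} reduces the general case to this one.

For an edge set $S$, let $\partial S$ be the set of sites of odd degree in $S$. Let $o_x(S)$ be the indicator of $x\in\partial S$, and let $k(S)=|\partial S|$. For $z,\theta\in[0,1]$, define
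\begin{equation}\label{eq:Y}
Y(z,\theta)=\sum_S z^{k(S)}\prod_{e\in S}\theta t_e
=2^{-N}\sum_\sigma\prod_x(1+z\sigma_x)\prod_{xy}(1+\theta t_{xy}\sigma_x\sigma_y).
\end{equation}
The second equality follows by expanding the products. Let $\mu=\mu_{z,\theta}$ be the distribution on edge sets proportional to the terms of the first sum. The factor that an edge contributes to \eqref{eq:Z} equals $(1+t_{xy}\sigma_x\sigma_y)/(1+t_{xy})$. Hence the partition function $Z_H$ of $H$ satisfies
\begin{equation}\label{eq:ratio}
Z_H=2^N\,\frac{Y(0,1)}{Y(1,1)},\qquad\text{and}\qquad Y(0,1)\le Y(z,1)\le(1+z)^NY(0,1).
\end{equation}
We will first raise $\theta$ from nearly $0$ to $1$ at $z=1$, and then lower $z$ from $1$ to nearly $0$.

We need a standard correlation bound.

\begin{lemma}\label{lem:dom}
For every edge set $F$ and site set $A$, we have $\mu(F\subseteq S,\ A\subseteq\partial S)\le z^{|A|}\prod_{e\in F}\theta t_e$.
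\end{lemma}

\begin{proof}
Join a new vertex to every site. Give the new edges weight $w_e=z$ and the old edges weight $w_e=\theta t_e$. Edge sets of $H$ correspond, with the same weights, to even subgraphs of the new graph. The event says that the even subgraph contains a certain set $F'$. Its weight is
\[
2^{-N-1}\sum_\sigma\prod_{xy\in F'}w_{xy}\sigma_x\sigma_y\prod_{xy\notin F'}(1+w_{xy}\sigma_x\sigma_y).
\]
The last product is nonnegative, so we may bound each $\sigma_x\sigma_y$ in the first product by $1$. This leaves $\prod_{e\in F'}w_e$ times the weight of the even subgraphs avoiding $F'$, and that weight is at most $Y(z,\theta)$.
\end{proof}

Let $L=\lceil C\log_2(N/\ep)\rceil$ for a large constant $C\ge17$, and put $\rho=(N+1)2^{-L}\le\frac12$. Lemma~\ref{lem:dom} and a union bound give
\[
\mu(\deg_S(x)\ge j)\le 3^j/j!,\qquad \mu(k(S)\ge j)\le(Nz)^j/j!.
\]
Call $S$ \emph{typical} if all its degrees are at most $L$ and $k(S)\le6Nz+L$. Since $j!\ge(j/e)^j$, a set drawn from $\mu$ is typical with probability at least $1-\rho$.

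Our state space $\Omega$ consists of the edge sets of maximum degree at most $2L$. Let $\pi=\pi_{z,\theta}$ be $\mu$ conditioned on $\Omega$. Then $\pi\le2\mu$, and a set drawn from $\pi$ is also typical with probability at least $1-\rho$.

We now define the chain, for $z,\theta>0$. Fix a number $R\ge2L+3$ and an integer $k_z$ between $12Nz+2L+2$ and $12Nz+3L$, and put $A_z=13N+3L/z$. A \emph{move} $(T,x,y)$, where $e=xy$ is an edge of $H$, leads from $T$ to the symmetric difference $T\oplus e$. It is \emph{allowed} if both sets lie in $\Omega$ and have at most $k_z$ odd sites. An allowed move has probability
\begin{equation}\label{eq:chain}
p(T,x,y)=\frac{z^{1-2o_x(T)}}{A_z}\cdot\frac{a_e(T)}{R},\qquad
a_e(T)=\begin{cases}1&e\in T,\\ \theta t_e&e\notin T.\end{cases}
\end{equation}
With the remaining probability the chain stays at $T$. This is well defined: if $k(T)\le k_z$, then $\sum_xz^{1-2o_x(T)}\le Nz+k_z/z\le A_z$ and $\sum_{e\ni x}a_e(T)\le R$. Adding $e=xy$ to $T$ multiplies its weight by $\theta t_ez^{1-2o_x(T)}z^{1-2o_y(T)}$. Therefore
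\begin{equation}\label{eq:balance}
\pi(T)\,p(T,x,y)=\pi(T\oplus e)\,p(T\oplus e,y,x),
\end{equation}
and the chain is reversible. We will not need it to be irreducible.

For a chain $P$ reversible with respect to $\pi$ and a real function $f$, write
\[
\cD(f)=\tfrac12\sum_{T,T'}\pi(T)P(T,T')\big(f(T)-f(T')\big)^2,\qquad \|f\|_\pi^2=\E_\pi f^2 .
\]
The property of an observable $E$ that our quantum algorithm uses is
\begin{equation}\label{eq:cov}
|\Cov_\pi(f,E)|\le\Gamma\sqrt{\cD(f)}+\eta\|f\|_\pi\qquad\text{for all real }f.
\end{equation}
A spectral gap $\delta$ implies \eqref{eq:cov} with $\Gamma^2=\mathbf{Var}_\pi(E)/\delta$ and $\eta=0$. For our chain we prove \eqref{eq:cov} directly.

\begin{lemma}[Covariance inequality]\label{lem:cov}
The chain \eqref{eq:chain} satisfies \eqref{eq:cov} with $\Gamma=11N\sqrt{LR}$ and $\eta=NL\sqrt{2\rho}$ in both of the following cases:
\begin{enumerate}
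\item[(a)] $E(S)=k(S)$, $\theta=1$ and $0<z\le1$;
\item[(b)] $E(S)=|S|$, $z=1$ and $0<\theta\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $S,S'$ be independent samples from $\pi$, so that $\Cov(f,E)=\E[f(S)(E(S)-E(S'))]$. Call the pair \emph{good} if
\[
k(S)+k(S')\le12Nz+2L\quad\text{and}\quad\deg_S(x)+\deg_{S'}(x)\le2L\ \text{ for all }x.
\]
Two typical sets form a good pair, and $0\le E\le NL$. By the Cauchy--Schwarz inequality, the pairs that are not good contribute at most $\eta\|f\|_\pi$ in absolute value.

Consider case (a). For each edge set $D$, fix a family $\cP(D)$ of directed simple paths as follows. Delete cycles from $D$ until a forest remains, which does not change $\partial D$. Then repeatedly remove a path that joins two leaves. The resulting paths are edge-disjoint, their endpoints list each site of $\partial D$ exactly once, and they have fewer than $N$ edges \emph{in total}. With $D=S\oplus S'$ we have $\partial D=\partial S\oplus\partial S'$, so
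\[
E(S)-E(S')=\sum_{\gamma\in\cP(D)}c_\gamma,\qquad
c_\gamma=\sum_{x\text{ an end of }\gamma}\big(o_x(S)-o_x(S')\big)\in[-2,2].
\]
For fixed $D$ and $\gamma$, the involution $(S,S')\mapsto(S\oplus\gamma,S'\oplus\gamma)$ only exchanges edges and odd sites between the two sets. It preserves $D$, goodness and the probability of a good pair, and it negates $c_\gamma$. The contribution of the good pairs is therefore
\begin{equation}\label{eq:switch}
\tfrac12\,\E\Big[\mathbf 1_{\rm good}\sum_{\gamma\in\cP(S\oplus S')}c_\gamma\big(f(S)-f(S\oplus\gamma)\big)\Big].
\end{equation}
For $e\in\gamma$, let $\gamma_e$ be the part of $\gamma$ before $e$, and put $T=S\oplus\gamma_e$ and $T'=S'\oplus\gamma_e$. Then $f(S)-f(S\oplus\gamma)$ is the sum over $e\in\gamma$ of the increments $f(T)-f(T\oplus e)$. By Cauchy--Schwarz, \eqref{eq:switch} has absolute value at most $\sqrt{X_1X_2}$. Here $X_1$ is the expected number of increments and $X_2$ is the expected sum of their squares, both counted on good pairs only.

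There are no paths unless $S$ or $S'$ has an odd site. Lemma~\ref{lem:dom} and $\pi\le2\mu$ thus give
\[
X_1\le N\min\{1,4Nz\},\qquad\text{whence}\qquad X_1A_z\le13N^2+12N^2L\le14N^2L .
\]

To bound $X_2$, suppose that $\gamma$ traverses $e$ from $x$ to $y$. The sets $T$, $T\oplus e$ and $T'$ are contained in $S\cup S'$, so they lie in $\Omega$. The first two have at most $k(S)+2$ odd sites, so the move $(T,x,y)$ is allowed. The tuple $(T,T',x,y)$ determines $D=T\oplus T'$, then the unique path $\gamma\in\cP(D)$ through $e$, and then $S$ and $S'$. Moreover,
\begin{equation}\label{eq:weights}
\pi(S)\pi(S')=\pi(T)\pi(T')\,z^{1-2o_x(T)}z^{1-2o_x(T')}.
\end{equation}
Indeed, the two pairs use the same multiset of edges, and in each pair exactly one set is odd at the start of $\gamma$. The only other parities that change are those at $x$, which give the stated factor. If $x$ is itself the start of $\gamma$, that factor equals $1$, as it should.

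If $e\notin T$ then $e\in T'$. Using $z^{1-2o}\le z+o/z$ for $o\in\{0,1\}$, Lemma~\ref{lem:dom} gives
\[
\sum_{T':\ e\in T\oplus T'}\pi(T')\,z^{1-2o_x(T')}\le2(z+1)\,a_e(T)\le4a_e(T).
\]
Summing \eqref{eq:weights} over $T'$, we obtain
\[
X_2\le4\sum_{(T,x,y)\text{ allowed}}\pi(T)\,z^{1-2o_x(T)}a_{xy}(T)\big(f(T)-f(T\oplus xy)\big)^2=8A_zR\,\cD(f).
\]
Hence $X_1X_2\le112N^2LR\,\cD(f)$, which proves (a).

In case (b), let $\cP(D)$ consist of the single edges of $D$, with $c_e=\mathbf 1_{e\in S}-\mathbf 1_{e\in S'}$. As $z=1$, parities affect neither the weights nor goodness. So \eqref{eq:switch}, \eqref{eq:weights} and the bound on $X_2$ hold as before. Now $X_1\le2\E_\pi|S|\le6N$ by Lemma~\ref{lem:dom} and \eqref{eq:degree}. Since $N\ge2$ and $L\ge17$, we again get $X_1A_1\le6N(13N+3L)\le14N^2L$.
\end{proof}

\section{Quantum Algorithm}

\subsection{Overview}

The algorithm has three stages:
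\begin{enumerate}
\item replace $G$ by an implicitly represented graph $H$ that satisfies \eqref{eq:degree}, has $N=\tO(n)$ sites, and has nearly the same partition function;
\item starting from the empty edge set, anneal in $\theta$ to prepare a quantum sample of $\pi_{1,1}$;
\item anneal in $z$, and read the ratio in \eqref{eq:ratio} from the phase that the state acquires.
\end{enumerate}
The last two stages take $\tO(\Gamma/\ep)=\tO(n\sqrt R/\ep)$ walk steps. A larger $R$ lets the chain reject more proposals, so that less has to be learned about $G$ in the first stage. We will take $R=\tO(1+\ep m/n)$.

\subsection{Black-Box Case}\label{sec:box}

Here $\Omega$ is any finite set with positive weights $w$ and an energy $E:\Omega\to[0,E_{\max}]$. For $\beta\in[0,b]$, let
\[
\pi_\beta(T)=\frac{w(T)e^{-\beta E(T)}}{Z_\beta},\qquad \ket{\pi_\beta}=\sum_T\sqrt{\pi_\beta(T)}\ket T,
\]
where $Z_\beta$ is the normalizing constant. Let $P_\beta$ be reversible with respect to $\pi_\beta$, and let $\hat P_\beta$ be the symmetric matrix with entries $\sqrt{\pi_\beta(T)/\pi_\beta(T')}\,P_\beta(T,T')$.

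Let $\cK$ be the tensor product of $\cH=\mathbb C^\Omega$ with an ancilla space. We identify $\cH$ with the subspace in which the ancilla is zero, and denote its projector by $\Pi$. We assume access to unitaries $U_\beta$ on $\cK$ with
\begin{equation}\label{eq:U}
U_\beta=U_\beta^\dagger,\qquad \Pi U_\beta\Pi=\hat P_\beta .
\end{equation}
The operator $(2\Pi-I)U_\beta$ is a form of Szegedy's walk. A \emph{walk step} is one controlled application of $U_\beta$, with $\beta$ read from a quantum register. In this subsection $b,\Gamma,E_{\max}\ge1$, and $\tO$ hides logarithms of the numerical parameters.

\begin{theorem}\label{th:box}
There is a constant $c>0$ with the following property. Let $\ep\in(0,1)$, and suppose that every $P_\beta$ satisfies \eqref{eq:cov} with $\eta\le c(\ep/(b\Gamma))^{3/2}$. Then $q=\ln(Z_0/Z_b)$ can be estimated to within $\ep/4$ with probability at least $\frac9{10}$. This uses $\tO(1)$ copies of a state within distance $\frac1{100}$ of $\ket{\pi_0}$, and $\tO(b\Gamma/\ep)$ walk steps, evaluations of $E$ and other gates.
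\end{theorem}

The proof rests on two lemmas. The first is a version of the dyadic factorization of \cite{CGJLWZ}. We include its short proof.

\begin{lemma}\label{lem:dyadic}
Let $M$ be a power of two and let $B$ be an orthogonal $2\times2$ matrix. Let $B_j$ apply $B$ to the coordinates $0$ and $j$ of $\mathbb C^{M+1}$. Then $B_M\cdots B_1$ can be implemented with $\operatorname{polylog}M$ gates.
\end{lemma}

\begin{proof}
We show by induction that the product has the form $(1\oplus X)\,g\,(1\oplus X')$. Here $g$ is orthogonal and acts only on coordinates $0$ and $1$, while $X$ and $X'$ are each products of $\log_2M$ multiply controlled one-qubit gates. For $M=1$ take $g=B$.

For $2M$, apply the claim to both halves. Operators on disjoint coordinates commute, so the product is $(1\oplus X\oplus X)\,g_2g_1\,(1\oplus X'\oplus X')$. The factor $g_2g_1$ is an orthogonal $3\times3$ matrix on coordinate $0$ and the first coordinates of the two halves. Its cosine--sine decomposition is $(1\oplus x)(g'\oplus1)(1\oplus x')$, with $x,g',x'$ orthogonal $2\times2$ matrices. The operator $X\oplus X$ is $X$ on the lower bits. Each of $x,x'$ is one gate on the new top bit, controlled by the lower bits.
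\end{proof}

\begin{lemma}[Annealing with a phase]\label{lem:anneal}
Suppose that every $P_\beta$ satisfies \eqref{eq:cov}, and let $\kappa\ge0$ and $\zeta\in(0,1)$. There is a circuit with $K=O((1+\kappa)b\Gamma/\zeta^2)$ walk steps, and $\tO(K)$ evaluations of $E$ and other gates, that maps $\ket{\pi_0}\ket0$ to within distance $\zeta+K^{3/2}\eta$ of $e^{i\kappa q}\ket{\pi_b}\ket0$.
\end{lemma}

\begin{proof}
We first express \eqref{eq:cov} in terms of $U_\beta$. Fix $\beta$, and put $g=(E-\E_{\pi_\beta}E)\ket{\pi_\beta}$ and $Q=I-\hat P_\beta\succeq0$. For $\phi=f\ket{\pi_\beta}$, inequality \eqref{eq:cov} gives
\[
\langle\phi,g\rangle\le\Gamma\|Q^{1/2}\phi\|+\eta\|\phi\|.
\]
The right side is the support function of the compact convex set $\{Q^{1/2}\omega+r:\|\omega\|\le\Gamma,\ \|r\|\le\eta\}$, so $g$ lies in this set. Projecting $\omega$ onto the range of $Q$, we may write $\omega=Q^{1/2}\chi$ with $\chi\in\cH$. By \eqref{eq:U}, the vector $u=(I-U_\beta)\chi$ satisfies
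\begin{equation}\label{eq:u}
U_\beta u=-u,\qquad\|\Pi u-g\|\le\eta,\qquad\|u\|^2=2\langle\chi,Q\chi\rangle\le2\Gamma^2.
\end{equation}
Also $U_\beta\ket{\pi_\beta}=\ket{\pi_\beta}$, because $\hat P_\beta$ fixes this vector and $U_\beta$ is unitary.

Next we twist the path of quantum samples. Let
\[
\varphi(\beta)=(Z_0/Z_\beta)^{i\kappa}e^{-i\kappa\beta E}\ket{\pi_\beta}.
\]
Its entries are $\pi_\beta^{1/2+i\kappa}\pi_0^{-i\kappa}$, so
\[
\varphi'=-(\tfrac12+i\kappa)(E-\E_{\pi_\beta}E)\,\varphi,\qquad\|\varphi''\|\le2(1+\kappa)^2E_{\max}^2 .
\]
Divide $[0,b]$ into $M$ intervals of length $h=b/M$, where $M$ is a power of two. Let $\beta_j$ be the midpoints, and put $\varphi_j=\varphi(\beta_j)$ and $\tilde U_j=e^{-i\kappa\beta_jE}U_{\beta_j}e^{i\kappa\beta_jE}$. Multiplying $u$ in \eqref{eq:u} by $-(\frac12+i\kappa)(Z_0/Z_{\beta_j})^{i\kappa}e^{-i\kappa\beta_jE}$ gives a vector $u_j$. With $\xi_j=\Pi u_j$ and $\Lambda=\sqrt2(1+\kappa)\Gamma$, we have
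\[
\tilde U_j\varphi_j=\varphi_j,\quad\tilde U_ju_j=-u_j,\quad\|u_j\|\le\Lambda,\quad\|\xi_j-\varphi'(\beta_j)\|\le(1+\kappa)\eta .
\]

We now define a unitary $\cS$ on $\cH\oplus\cK_1\oplus\dots\oplus\cK_M$, where each $\cK_j$ is a copy of $\cK$. Let $\alpha=\sqrt{h\Lambda/2}$. Let $B_j$ be the reflection of $\cH\oplus\Pi\cK_j$ that fixes the vectors $(\phi,\alpha\phi)$ and negates the vectors $(-\alpha\phi,\phi)$, extended by the identity. The unitary $\cS$ first applies $W_j=(2\Pi-I)\tilde U_j$ to every $\cK_j$, and then applies $B_1,\dots,B_M$ in this order. With the index of the summand held in a register, the first part takes a single walk step. The second part is the circuit of Lemma~\ref{lem:dyadic} on that register, controlled on $\Pi$.

Consider the vectors $v_j=\alpha\varphi_j-\frac h{2\alpha}u_j\in\cK_j$. We have $W_jv_j=v_j+\frac h\alpha\xi_j$, and
\[
\big(\varphi_j-\tfrac h2\xi_j,\ \Pi W_jv_j\big)=(\varphi_j,\alpha\varphi_j)+\tfrac h{2\alpha}(-\alpha\xi_j,\xi_j).
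\]
The reflection $B_j$ negates the second term, and $W_jv_j$ agrees with $v_j$ outside the range of $\Pi$. This gives the exact identity
\begin{equation}\label{eq:step}
B_j\big(\varphi_j-\tfrac h2\xi_j,\ W_jv_j\big)=\big(\varphi_j+\tfrac h2\xi_j,\ v_j\big).
\end{equation}
By Taylor's theorem, $\varphi_j\pm\frac h2\xi_j$ is within $\frac h2(1+\kappa)\eta+\frac{h^2}4(1+\kappa)^2E_{\max}^2$ of $\varphi(\beta_j\pm\frac h2)$. We apply \eqref{eq:step} for $j=1,\dots,M$, making two such replacements each time. With $v=\bigoplus_jv_j$, this yields
\begin{equation}\label{eq:transduce}
\big\|\cS(\varphi(0)\oplus v)-\varphi(b)\oplus v\big\|\le\tau:=(1+\kappa)b\eta+\tfrac12bh(1+\kappa)^2E_{\max}^2 .
\end{equation}
The vectors $\varphi_j$ and $u_j$ lie in different eigenspaces of $\tilde U_j$, so
\[
\|v\|^2\le M\Big(\alpha^2+\frac{h^2\Lambda^2}{4\alpha^2}\Big)=b\Lambda .
\]

The catalyst $v$ need not be prepared, by the reuse argument of \cite{BJY}. Let $K$ be the least power of two with $K\ge16b\Lambda/\zeta^2$. Spread the input $\varphi(0)=\ket{\pi_0}$ uniformly over a direct sum of $K$ copies of $\cH$. Apply $\cS$ to each copy in turn, always with the same spaces $\cK_j$, and then undo the spreading. If the spaces $\cK_j$ initially held $v/\sqrt K$, then by \eqref{eq:transduce} the result would be within $K\cdot\tau/\sqrt K$ of $\varphi(b)\oplus v/\sqrt K$. They actually hold the zero vector, so the distance from $\varphi(b)\oplus0$ is at most
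\[
\frac{2\|v\|}{\sqrt K}+\sqrt K\,\tau\le\frac\zeta2+K^{3/2}\eta+\frac{\sqrt K\,b^2(1+\kappa)^2E_{\max}^2}{2M}.
\]
A polynomially large $M$ makes the last term at most $\zeta/2$, and $M$ enters the cost only through its logarithm. A final application of $e^{i\kappa bE}$ turns $\varphi(b)$ into $e^{i\kappa q}\ket{\pi_b}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:box}]
Let $\kappa\le2/\ep$. Prepare a control qubit in the state $\ket+$. Depending on its value, run Lemma~\ref{lem:anneal} with parameter $0$ or $\kappa$, and with $\zeta=\frac1{100}$. In both cases $K=O(b\Gamma/\ep)$, so $K^{3/2}\eta\le\frac1{100}$ if $c$ is small. The result is within $0.03$ of
\[
\tfrac1{\sqrt2}\big(\ket0+e^{i\kappa q}\ket1\big)\ket{\pi_b}\ket0 .
\]
The Pauli $X$ and $Y$ expectations of the control are thus within $0.06$ of $\cos\kappa q$ and $\sin\kappa q$. Estimating each to within $0.04$ by repetition determines $\kappa q$ modulo $2\pi$ to within $\frac14$.

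As in Kitaev's phase estimation \cite{Kitaev}, we do this for $\kappa_j=2^j/(bE_{\max})$, $j=0,1,\dots$, stopping at the first $\kappa_j\ge1/\ep$. Since $\kappa_0q\in[0,1]$, the first estimate is unambiguous. Knowing $\kappa_jq$ to within $\frac14$ gives $\kappa_{j+1}q$ to within $\frac12$, which fixes the multiple of $2\pi$ in the next estimate. The last estimate gives $q$ to within $\ep/4$. By Hoeffding's inequality, $\tO(1)$ repetitions make all rounds succeed together with probability $\frac9{10}$.
\end{proof}

\subsection{Quantum FPRAS}\label{sec:fpras}

We return to an arbitrary input graph $G$. We use four known tools. In each, the error probability can be made inverse polynomial in $n/\ep$.
\begin{enumerate}
\item[(T1)] If membership of an edge in a subgraph of $G$ can be tested in time $\tO(1)$, then the components of the subgraph can be found in time $\tO(\sqrt{mn})$. This is the minimum spanning forest algorithm of \cite{DHHM} with two edge weights.
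\item[(T2)] A quantum algorithm that runs in time $t$ with query access to a uniformly random string of polynomial length can be simulated without that string in time $\tO(t)$ \cite{AdW}.
\item[(T3)] All $s$ marked items among $O(m)$ items can be found in time $\tO(\sqrt{m(s+1)})$, by repeated quantum search \cite{BHMT}.
\item[(T4)] Given access to $d$ numbers in $[0,1]$ with sum $s$, amplitude estimation \cite{BHMT} finds a number in $[s,2s+1]$ in time $\tO(\sqrt d)$.
\end{enumerate}
We also use two facts about the random-cluster measure with cluster weight $2$ and edge parameters $1-e^{-2J_e}$ \cite[Chapters 1 and 3]{Grimmett}. Giving each of its components an independent uniform spin produces the Ising Gibbs distribution. Furthermore, it stochastically dominates independent percolation with edge probabilities $\tanh J_e$.

The first step identifies spins that almost always agree. Part (ii) below is a sampling bound of the kind used in \cite{KKT}.

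\begin{lemma}[Contraction]\label{lem:blocks}
In time $\tO(\sqrt{mn})$ we can partition $V$ into blocks such that, with probability at least $1-\ep/100$,
\begin{enumerate}
\item[(i)] a Gibbs sample is constant on every block with probability at least $1-\ep/100$, and
\item[(ii)] the edges between different blocks have total coupling $\tO(n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $r=\lceil C\log_2(n/\ep)\rceil$. Consider the percolation that keeps each edge independently with probability $1-e^{-J_e/r}$. Using (T1) and (T2), find the components of $r$ independent copies of it. Put two vertices in the same block if they are connected in all $r$ copies.

Call a pair of vertices \emph{tight} if one copy connects it with probability at least $\frac12$. Except with probability $n^22^{-r}$, every pair within a block is tight. The union of $r$ independent copies connects a tight pair with probability at least $1-2^{-r}$. This union is the percolation with edge probabilities $1-e^{-J_e}\le\tanh J_e$. By the two facts above, the spins of a tight pair differ with probability at most $2^{-r}$. A union bound over pairs gives (i).

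Now fix a partition of $V$ whose crossing edges have total coupling greater than $r(n\ln n+r)$. One copy keeps none of these edges with probability at most $n^{-n}e^{-r}$, and there are at most $n^n$ partitions. So, except with probability $re^{-r}$, in each copy the coupling between different components is at most $r(n\ln n+r)$. Every edge between blocks joins different components in some copy, which gives (ii).
\end{proof}

We now construct $H$. Call an edge of $G$ \emph{external} if it joins two blocks and has positive coupling. Call it \emph{heavy} if, in addition, $J_e>\ep$. There are $\tO(n/\ep)$ heavy edges, and (T3) lists them in time $\tO(\sqrt{mn/\ep})$.

Let $d_v$ be the total coupling of the external edges at $v$. Applying (T4) to those that are not heavy, we find $\tilde d_v\in[d_v,2d_v+1]$ for all $v$. This takes time $\tO(n+\sum_v\sqrt{\deg v})=\tO(\sqrt{mn})$. Replace each vertex $v$ by
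\begin{equation}\label{eq:copies}
c_v=\Big\lceil1+\tilde d_v+\frac nm\deg v\Big\rceil
\end{equation}
sites, so that $n\le N=\sum_vc_v=\tO(n)$. Join all the sites of a block by a path with infinite couplings. For each external edge $uv$, join every site of $u$ to every site of $v$ with coupling $J_{uv}/(c_uc_v)$. These last edges are never written down.

The weights $t_e$ at a site of $v$ sum to at most $2+d_v/c_v\le3$, so \eqref{eq:degree} holds. The partition function $Z_H$ is exactly the part of the sum \eqref{eq:Z} over configurations that are constant on blocks. Hence
\begin{equation}\label{eq:ZH}
(1-\ep/100)\,Z\le Z_H\le Z .
\end{equation}

\begin{lemma}\label{lem:walk}
Let $R=2L+3+\ep m/n$. After $\tO(n/\ep)$ further preprocessing, a walk step for the chain \eqref{eq:chain} on $H$ takes time $\tO(1)$. So does an evaluation of $k(T)$ or $|T|$.
\end{lemma}

We prove Lemma~\ref{lem:walk} in Appendix~\ref{sec:walk}, and now assemble the algorithm.

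\begin{proof}[Proof of Theorem~\ref{th:main}]
Construct $H$ as above, with failure probability at most $\ep/50$. Define $b$ by $e^{-b}=\ep^2/(10^6N)$. We use two families of the form treated in Section~\ref{sec:box}, both with $\beta\in[0,b]$ and $E_{\max}=NL$:
\[
\begin{array}{llll}
\text{first family:}&z=1,&\theta=e^{\beta-b},&E(S)=NL-|S|;\\
\text{second family:}&z=e^{-\beta},&\theta=1,&E(S)=k(S).
\end{array}
\]
The first ends at $\pi_{1,1}$, where the second begins. By Lemma~\ref{lem:cov}, both satisfy \eqref{eq:cov} with
\[
\Gamma=11N\sqrt{LR}=\tO\big(n+\sqrt{\ep mn}\big),\qquad\eta=NL\sqrt{2(N+1)}\;2^{-L/2}.
\]
Choosing the constant $C$ large makes $\eta$ and $\rho$ smaller than any prescribed inverse polynomial in $N/\ep$. In particular, the hypothesis of Theorem~\ref{th:box} holds, and $K^{3/2}\eta\le\ep/1000$ in every use of Lemma~\ref{lem:anneal} below.

At the start of the first family, the empty set has probability at least $1-\frac32Ne^{-b}$. The basis state $\ket\emptyset$ is therefore within $\sqrt{3Ne^{-b}}<\ep/500$ of the initial quantum sample. Lemma~\ref{lem:anneal} with $\kappa=0$ and $\zeta=\frac1{200}$ then prepares $\ket{\pi_{1,1}}$ to within $\frac1{100}$, using $\tO(\Gamma)$ walk steps.

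Apply Theorem~\ref{th:box} to the second family to obtain an estimate $\hat q$ of $q$, and output $\hat Z=2^Ne^{-\hat q}$. Restricting to $\Omega$ changes each $Y(z,1)$ by a factor in $[1-\rho,1]$. Together with \eqref{eq:ratio} and \eqref{eq:ZH}, this shows that $2^Ne^{-q}$ is within a factor $e^{\ep/10}$ of $Z$. With probability at least $\frac9{10}-\frac1{50}$, we thus have $|\ln(\hat Z/Z)|\le0.35\,\ep$, which gives relative error at most $\ep$. By Lemma~\ref{lem:walk}, the total time is
\[
\tO\Big(\sqrt{mn/\ep}+\frac n\ep+\frac\Gamma\ep\Big)=\tO\Big(\sqrt{mn/\ep}+\frac n\ep\Big).
\]
The circuit has polynomial size, so computing its rotations to polylogarithmically many bits adds negligible error.

To sample, run Lemma~\ref{lem:anneal} along both families with $\kappa=0$ and $\zeta=\ep/100$, and measure $S$. This takes time $\tO(\Gamma/\ep^2)=\tO(\sqrt{mn}/\ep^2)$. The distribution $\mu_{0,1}$ is $\mu_{z,1}$ conditioned on $\partial S=\emptyset$, an event of probability at least $1-Nz$. So the law of $S$ is within $\ep/10$ of $\mu_{0,1}$.

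Adding each edge of $H$ independently with probability $t_e$ to a sample of $\mu_{0,1}$ gives the random-cluster measure \cite[Theorem 3.5]{GrJ}. This also holds for unequal weights: a set $F$ with $\nu$ components has $2^{|F|-N+\nu}$ even subgraphs, so it arises with probability proportional to $2^\nu\prod_{e\in F}2t_e\prod_{e\notin F}(1-t_e)$. All path edges are added. An external edge $uv$ of $G$ has at least one copy added with probability $1-(1-\tanh(J_{uv}/(c_uc_v)))^{c_uc_v}$, independently of the others. We find the components of this percolation on $G$ by (T1) and (T2). We merge them along the blocks and the $\tO(n)$ edges of $S$, and give each resulting component a uniform spin. By Lemma~\ref{lem:blocks}(i), the outcome is within total variation distance $\ep$ of the Gibbs distribution of $G$.
\end{proof}

\section{Lower Bound}\label{sec:lower}

We use the basic adversary bound \cite{Ambainis}. Let $\mathcal X$ and $\mathcal Y$ be disjoint sets of bit strings. Suppose that each string in $\mathcal X$ is at Hamming distance one from at least $s$ strings in $\mathcal Y$, and each string in $\mathcal Y$ from at least $s'$ strings in $\mathcal X$. Then distinguishing the two sets with bounded error takes $\Omega(\sqrt{ss'})$ quantum queries.

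\begin{proof}[Proof of Theorem~\ref{th:lower}]
Put
\[
a=\lfloor n/2\rfloor,\qquad\Delta=\lfloor m/n\rfloor,\qquad d=\min\big\{\lfloor\Delta/2\rfloor,\lfloor1/(100\ep)\rfloor\big\}\ge1.
\]
Join $n-a$ vertices by a path with infinite couplings. Join each of the other $a$ vertices, called \emph{rows}, to $\Delta$ fixed vertices of the path. This graph has at most $m$ edges. Each edge at a row has coupling $0$ or $1/(2d)$, and these choices are the input bits. If row $u$ has $j_u$ nonzero couplings, then
\[
Z=2\prod_u\big(1+e^{-j_u/d}\big).
\]
Consider the inputs with $j_u\in\{d,d+1\}$ for all rows. Let $\mathcal X$ contain those in which $\lfloor a/2\rfloor$ rows have $j_u=d+1$, and let $\mathcal Y$ contain those with one more such row. The value of $Z$ is constant on each set, and the ratio of the two values is
\[
\frac{1+e^{-1}}{1+e^{-1-1/d}}\ge1+\frac1{6d}>\frac{1+\ep}{1-\ep}.
\]
An estimate of $Z$ therefore distinguishes $\mathcal X$ from $\mathcal Y$. As the last inequality is strict, large finite couplings on the path would serve equally well.

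We have $s=\lceil a/2\rceil(\Delta-d)=\Omega(m)$ and $s'=(\lfloor a/2\rfloor+1)(d+1)=\Omega(nd)$. This gives the quantum bound $\Omega(\sqrt{mnd})=\Omega(\min\{m,\sqrt{mn/\ep}\})$. On a fixed input in $\mathcal X$, a randomized algorithm with success probability $\frac34$ must query each of the $s$ sensitive bits with probability at least $\frac12$. This gives the classical bound.
\end{proof}

\section{Conclusions}\label{sec:conclusions}

Up to logarithmic factors, approximating the ferromagnetic Ising partition function takes quantum time $\sqrt{mn/\ep}$ for $n/m\le\ep\le1/100$. The algorithm uses no spectral gap. It only has to move probability in the direction in which the annealing changes the distribution, and a forest of paths is enough for that.

Two questions remain. For $\ep<n/m$ the whole input can be read within the time bound, so query lower bounds cannot decide whether the term $n/\ep$ is necessary. Also, Theorem~\ref{th:box} holds for arbitrary reversible chains, but Lemma~\ref{lem:cov} relies on the correlation bound of Lemma~\ref{lem:dom}. The permanent, proposed as a target in \cite{WCAN}, has a similar structure of alternating paths but no such bound. There, suitable weights for the unmatched vertices must be learned first, and we do not know how to do so at comparable cost.

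\appendix
\section{Quantum Walk from the Classical Chain}\label{sec:walk}

\begin{proof}[Proof of Lemma~\ref{lem:walk}]
We store $T\in\Omega$ as one sorted array of $2L$ slots per site, listing its neighbors in $T$. We also store $|T|$, and a fixed balanced binary tree over the sites in which each node holds the number of odd sites below it. This encoding depends only on $T$ and uses $\tO(N)$ qubits. With random access, we can read $|T|$ and $k(T)$, test whether a move is allowed, and toggle an edge reversibly, each in time $\tO(1)$.

For an edge $e$ of $G$, put $\bar J_e=J_e$ if $e$ is heavy and $\bar J_e=\ep$ otherwise. In the preprocessing we sort the heavy positions in each adjacency list and store their prefix sums. The sum of $\bar J_e$ over any interval of a list is then computable in time $\tO(1)$. By \eqref{eq:copies},
\begin{equation}\label{eq:envelope}
\frac1{c_v}\sum_{e\ni v}\bar J_e\le\frac{d_v+\ep\deg v}{c_v}\le1+\frac{\ep m}n .
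\end{equation}

We construct a unitary $\mathcal V$, controlled by $T$, such that
\begin{equation}\label{eq:update}
\mathcal V\ket T\ket0=\ket T\Big(\sum_{(T,x,y)\text{ allowed}}\sqrt{p(T,x,y)}\ket{x,y}\ket0+\ket{\perp_T}\Big),
\end{equation}
where every basis state in $\ket{\perp_T}$ has a rejection flag set. Weights with efficiently computable interval sums can be loaded into amplitudes one bit at a time \cite{GR}. We send any unused probability to a rejection flag.

If $k(T)>k_z$, reject. Otherwise use the tree of counts to prepare $x$ with squared amplitude $z^{1-2o_x(T)}/A_z$. Suppose $x$ is a site of the vertex $v$. Prepare a superposition of three kinds of proposals for $y$:
\begin{enumerate}
\item a neighbor of $x$ in $T$, each with squared amplitude $1/R$;
\item a neighbor of $x$ on the path of its block, each with squared amplitude $1/R$;
\item an entry $e=vu$ of the adjacency list of $v$, with squared amplitude $\bar J_e/(c_vR)$, followed by a uniform superposition over the $c_u$ sites $y$ of $u$.
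\end{enumerate}
By \eqref{eq:envelope} and the choice of $R$, the total probability is at most $1$. Reject a proposal of the second or third kind if $xy\in T$. Reject one of the third kind also if $e$ is not external.

Each remaining proposal of these two kinds has squared amplitude at least $t_{xy}/R$. For the third kind this follows from $t_{xy}\le J_e/(c_uc_v)\le\bar J_e/(c_uc_v)$. Query the coupling and rotate a flag, so that the unrejected part has squared amplitude exactly $\theta t_{xy}/R$. Finally, reject all moves that are not allowed. On the unrejected part, the kind of proposal and the list position are functions of $(T,x,y)$. We compute them by binary search in the sorted lists and erase them. This gives \eqref{eq:update} in time $\tO(1)$. The parameters $z$ and $\theta$ enter only through arithmetic, so they may be held in a quantum register.

Let $\mathcal F$ map $\ket T\ket{x,y}\ket0$ to $\ket{T\oplus xy}\ket{y,x}\ket0$ for each allowed move, and fix all other basis states. It is an involution, so $U=\mathcal V^\dagger\mathcal F\mathcal V$ is a Hermitian unitary. The diagonal entry of $\Pi U\Pi$ at $T$ is $\|\perp_T\|^2$, the holding probability. By \eqref{eq:balance}, the entry between $T$ and $T\oplus e$ is
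\[
\sum_{(x,y):\ xy=e}\sqrt{p(T,x,y)\,p(T\oplus e,y,x)}=\sqrt{\frac{\pi(T)}{\pi(T\oplus e)}}\;P(T,T\oplus e),
\]
and all other entries vanish. Thus $U$ satisfies \eqref{eq:U}.
\end{proof}

\end{document}
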